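\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\title{The joint spectrum of regular and uniform \\ Diophantine exponents \\ of a matrix and its transpose}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\renewcommand{\vec}[1]{\mathbf{#1}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gS}{\mathfrak{S}}
\newcommand{\gL}{\mathfrak{L}}
\newcommand{\ga}{\mathfrak{a}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\tr}[1]{{#1}^\intercal}

\begin{document}

\maketitle

\begin{abstract}
Laurent found all the quadruples formed by the regular and uniform Diophantine exponents of a $1\times2$ matrix and its transpose. We solve this problem for $2\times2$ matrices with finite exponents. The answer consists of three known transference inequalities, two further ones, and a resonance condition with an integer parameter. We also prove that for all $m,n\geq2$ the spectrum of the four exponents of $n\times m$ matrices is not semialgebraic. So for such matrices no finite system of polynomial transference inequalities is complete.
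\end{abstract}

\section{Introduction}

Let $\Theta$ be a real matrix with $n$ rows and $m$ columns, and let $d=m+n$. We are interested in approximate integer solutions of the two systems
\begin{equation} \label{eq:systems}
  \Theta\vec x=\vec y,\qquad\tr\Theta\vec y=\vec x\qquad(\vec x\in\R^m,\ \vec y\in\R^n).
\end{equation}
Throughout the paper $|\cdot|$ is the sup-norm.

\begin{definition}
Consider the inequalities $|\vec x|\leq t$, $|\Theta\vec x-\vec y|\leq t^{-\gamma}$. The \emph{regular exponent} $\beta$ of $\Theta$ is the supremum of those $\gamma$ for which they have a nonzero integer solution for an unbounded set of $t>0$. The \emph{uniform exponent} $\alpha$ is the supremum of those $\gamma$ for which they have one for all large $t$. The exponents of $\tr\Theta$ are denoted by $\beta^\ast$, $\alpha^\ast$. The \emph{spectrum} $\gS_{m,n}\subset\R^4$ is the set of all the finite quadruples $(\alpha,\beta,\alpha^\ast,\beta^\ast)$ obtained in this way.
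\end{definition}

Every transference inequality for these exponents is a restriction on $\gS_{m,n}$, and one would like to know all such restrictions. We find them for $m=n=2$. We also show that, whenever $m,n\geq2$, they cannot be reduced to finitely many polynomial inequalities. Only finite exponents are considered, so the systems \eqref{eq:systems} have no nonzero integer solutions.

Section \ref{sec:known} reviews the earlier work, and Section \ref{sec:results} contains the main statements. In Section \ref{sec:templates} we pass to the parametric geometry of numbers and formulate a discrete model for the intermediate exponents. The proofs occupy Sections \ref{sec:proof_1} and \ref{sec:proof_2}.

\section{Known results} \label{sec:known}

\subsection{Inequalities}

F.~Dyson \cite{dyson} extended Khintchine's transference theorem to all matrices in the form
\begin{equation} \label{eq:dyson}
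  \beta^\ast\geq\frac{n\beta+n-1}{(m-1)\beta+m}\,.
\end{equation}
O.~N.~German \cite{german_transference} obtained inequalities involving the uniform exponents. For $\alpha\geq1$ they read
\begin{equation} \label{eq:german}
  \alpha^\ast\geq\frac{n-\alpha^{-1}}{m-1}\,,\qquad
  \beta^\ast\geq\frac{(n-1)(1+\beta^{-1})-(\alpha^{-1}-1)}{(m-1)(1+\beta^{-1})+(\alpha^{-1}-1)}\,.
\end{equation}
In \cite{german_splitting} (see also \cite{german_acta}) he split them into chains of inequalities for intermediate exponents. The essential link there is an estimate for the product of the first two successive minima. The same product is the main tool in our Section \ref{sec:proof_1}.

For $m=2$ V.~Jarn\'{\i}k \cite{jarnik} proved that $\beta\geq\alpha(\alpha-1)$, and N.~G.~Moshchevitin \cite{moshchevitin} improved this for small $\alpha$ under a nondegeneracy condition. For $\min(m,n)=1$ the optimal lower bound for $\beta$ in terms of $\alpha$ is due to A.~Marnat and Moshchevitin \cite{marnat_moshchevitin}. More references can be found in the survey \cite{german_survey}.

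\subsection{Spectra}

For $m=2$, $n=1$ M.~Laurent \cite{laurent} showed that the spectrum is given by
\[ \alpha\geq2,\qquad\alpha^\ast=1-\alpha^{-1},\qquad
   \frac{\beta(\alpha-1)}{\beta+\alpha}\leq\beta^\ast\leq\frac{\beta-\alpha+1}{\alpha}\,. \]
He asked for an extension to subspaces of any dimension, that is, to arbitrary matrices. For $\min(m,n)=1$ D.~Roy \cite{roy_spectrum} found the spectrum of the regular intermediate exponents, and Marnat \cite{marnat} found that of $(\alpha,\alpha^\ast)$. In the same setting Roy \cite{roy_topology} observed that all the known spectra are semialgebraic, and proved this for a general class of spectra with $d=3$. We know of no published description of $\gS_{m,n}$ with $m,n\geq2$.

\section{The joint spectrum} \label{sec:results}

\subsection{Two forms in two variables}

The \emph{transpose} of a statement is obtained by interchanging starred and unstarred quantities. For $m=n=2$ Dirichlet's theorem gives $\alpha,\alpha^\ast\geq1$. The inequalities \eqref{eq:dyson}, \eqref{eq:german} for $\Theta$ and $\tr\Theta$ amount to
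\begin{gather}
  \alpha^\ast\geq2-\alpha^{-1}, \label{eq:A} \\
  \beta\geq\frac{2\beta^\ast+1}{\beta^\ast+2}\,, \label{eq:B} \\
  1+\beta\geq\frac{2\alpha^\ast(1+\beta^\ast)}{\alpha^\ast+\beta^\ast} \label{eq:C}
\end{gather}
and their transposes. For $\alpha,\alpha^\ast>1$ we add to this list
\begin{gather}
  \beta\geq\alpha\alpha^\ast\,\frac{\alpha-1}{\alpha^\ast-1}\,, \label{eq:D} \\
  1+\beta\geq\alpha\alpha^\ast\Big(1+\frac1{\beta^\ast}\Big). \label{eq:E}
\end{gather}
The remaining condition needs some notation. Set $\sigma=\alpha-1$, $\tau=\alpha^\ast-1$,
\[ \xi=\frac\tau\sigma\,,\qquad\eta=\frac{1+\beta^\ast}{1+\beta}\,,\qquad
   u=\frac1{1+\beta-\alpha\alpha^\ast}\,,\qquad v=\frac{1+\tau\beta^\ast/\alpha^\ast}{\beta-\sigma}\,, \]
\[ H_1=\frac{\beta^\ast}{\alpha\alpha^\ast}\,,\qquad H_2=\frac{\beta^\ast-\sigma}{1+\alpha\sigma}\,,\qquad H=\min(H_1,H_2), \]
\[ L(x)=\sigma x+1,\qquad M(x)=\frac{\beta x-L(x)}{\sigma}\,,\qquad R(x)=\frac{M(x)}{\alpha x}\,. \]
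We write $L^k$, $M^k$ for the iterates of the affine maps $L$, $M$. Transposition inverts both $\xi$ and $\eta$, so there is no loss in assuming that $\xi\leq\eta$.

\begin{theorem} \label{t:2x2}
Let $1\leq\alpha\leq\beta<\infty$ and $1\leq\alpha^\ast\leq\beta^\ast<\infty$.

\textup{(i)} Suppose that $\alpha,\alpha^\ast>1$ and $\xi\leq\eta$. Then $(\alpha,\beta,\alpha^\ast,\beta^\ast)\in\gS_{2,2}$ if and only if \eqref{eq:A}--\eqref{eq:E} hold together with their transposes and, in case
\begin{equation} \label{eq:resonant}
  (2-\alpha)\beta^\ast<\alpha\alpha^\ast,
\end{equation}
there is an integer $k\geq0$ such that
\begin{equation} \label{eq:resonance}
  L^k(\xi)\leq H,\qquad M^k(\xi)\geq u,\qquad M^k(R(v))\geq v.
\end{equation}

\textup{(ii)} Suppose that $\min(\alpha,\alpha^\ast)=1$. Then the quadruple belongs to $\gS_{2,2}$ if and only if $\alpha=\alpha^\ast=1$ and \eqref{eq:B} holds together with its transpose.
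\end{theorem}

To see the effect of \eqref{eq:resonance}, take $\alpha=\alpha^\ast\geq2$, $\beta=\alpha^2$, $\beta^\ast=\alpha^2z$. Then \eqref{eq:A}--\eqref{eq:E} and their transposes reduce to $z\geq1$, and \eqref{eq:resonance} becomes
\[ L^k(1)\leq z,\qquad M^k(z/v)\geq v,\qquad\text{where }\ v=\frac{1+\alpha\sigma z}{1+\alpha\sigma}\in\Big[\frac{2z}3,z\Big]. \]
For $\alpha=2$ we get the following statement: \emph{if $\alpha=\alpha^\ast=2$ and $\beta=4$, then the finite values of $\beta^\ast$ form the set $\{4\}\cup[8,\infty)$}. For every $\alpha\geq2$ the $k$-th condition holds at $z=L^k(1)$ and implies $(\alpha-1)^k\leq z\leq\frac94(\alpha+1)^k$. Hence the number of gaps in the set of values of $\beta^\ast$ tends to infinity with $\alpha$.

\subsection{Arbitrary dimensions}

In general we look at the spectrum on the logarithmic scale. Let $\gL_{m,n}\subset\R^4$ be the set of all the limits
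\[ (a,b,a^\ast,b^\ast)=\lim_{\nu\to\infty}\frac1{\varkappa_\nu}
   \Big(\ln(1+\alpha_\nu),\ln(1+\beta_\nu),\ln(1+\alpha^\ast_\nu),\ln(1+\beta^\ast_\nu)\Big), \]
where $(\alpha_\nu,\beta_\nu,\alpha^\ast_\nu,\beta^\ast_\nu)\in\gS_{m,n}$ and $\varkappa_\nu\to+\infty$.

\begin{theorem} \label{t:general}
Let $m,n\geq2$, let $a,a^\ast,\gamma,\gamma^\ast\geq0$, and set $\vec w=(a,a+\gamma,a^\ast,a^\ast+\gamma^\ast)$.

\textup{(i)} If $\vec w\in\gL_{m,n}$, then
\begin{equation} \label{eq:log}
  a\leq(m-2)\gamma+\min(\gamma,\gamma^\ast),\qquad a^\ast\leq(n-2)\gamma^\ast+\min(\gamma,\gamma^\ast).
\end{equation}

\textup{(ii)} If $\gamma,\gamma^\ast>0$ and one of them is an integer multiple of the other, then \eqref{eq:log} implies that $\vec w\in\gL_{m,n}$.

\textup{(iii)} If $\gamma,\gamma^\ast>0$, $\vec w\in\gL_{m,n}$, and both relations \eqref{eq:log} are equalities, then one of $\gamma$, $\gamma^\ast$ is an integer multiple of the other.
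\end{theorem}

\begin{corollary}
For all $m,n\geq2$ the set $\gS_{m,n}$ is not semialgebraic. Moreover, it is not definable in any o-minimal expansion of the real field.
\end{corollary}

\begin{proof}
By Speissegger's theorem \cite{speissegger}, an o-minimal expansion of the real field stays o-minimal when $\exp$ is added to it. The set $\gL_{m,n}$ is definable from $\gS_{m,n}$ and $\exp$. By Theorem \ref{t:general}, the numbers $\rho\geq1$ for which
\[ \big(m-1,\ m,\ (n-2)\rho+1,\ (n-1)\rho+1\big)\in\gL_{m,n} \]
are exactly the positive integers. This set is not a finite union of points and intervals.
\end{proof}

The use of o-minimality for logarithmic limit sets of real sets goes back to Alessandrini \cite{alessandrini}. For $m,n\geq2$ with $(m,n)\neq(2,2)$ we do not obtain an exact description of $\gS_{m,n}$.

\section{Templates and schemes} \label{sec:templates}

Let $\lambda_1(q),\ldots,\lambda_d(q)$ be the successive minima of the parallelepiped $|\vec x|\leq1$, $|\Theta\vec x-\vec y|\leq e^{-q}$ with respect to $\Z^d$. For $1\leq p\leq m$ the intermediate exponents $\ga_p$, $\gb_p$ of $\Theta$ are given by
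\begin{equation} \label{eq:exponents}
  1+\ga_p=\liminf_{q\to\infty}\frac{pq}{\ln(\lambda_1\cdots\lambda_p)}\,,\qquad
  1+\gb_p=\limsup_{q\to\infty}\frac{pq}{\ln(\lambda_1\cdots\lambda_p)}
\end{equation}
(this is \cite[Proposition 1]{german_splitting} after a change of variable). In particular, $\ga_1=\alpha$ and $\gb_1=\beta$. The other intermediate exponents are $\ga_{d-p}=\ga_p^\ast$, $\gb_{d-p}=\gb_p^\ast$ with $1\leq p\leq n$. By Mahler's theorem on polar bodies, the minima attached to $\tr\Theta$ satisfy $\ln\lambda_j^\ast=q-\ln\lambda_{d+1-j}+O(1)$.

\begin{definition}
A \emph{template} is a continuous piecewise linear map $P=(P_1,\ldots,P_d):[q_0,\infty)\to\R^d$ such that

-- $P_1\leq\ldots\leq P_d$ and $P_1+\ldots+P_d=nq$;

-- all the slopes of each $P_j$ lie in $[0,1]$;

-- on every interval where $P_j<P_{j+1}$, the function $F_j=P_1+\ldots+P_j$ is convex and has integer slopes.
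\end{definition}

The functions $P_j^\ast=q-P_{d+1-j}$ form a template with $m$, $n$ interchanged, and $F_j=(j-m)q+F_{d-j}^\ast$. The next statement is due to T.~Das, L.~Fishman, D.~Simmons and M.~Urba\'nski \cite[Section 5]{dfsu}. It extends to matrices the theory of Schmidt and Summerer \cite{schmidt_summerer} and Roy \cite{roy_annals}.

\begin{proposition} \label{prop:dfsu}
For every $\Theta$ there is a template $P$ such that all the differences $P_j-\ln\lambda_j$ are bounded. Conversely, for every template there is such a matrix $\Theta$.
\end{proposition}

The balanced templates $\vec f(t)$ of \cite{dfsu} turn into ours by $q=t/m+t/n$, $P_j=f_j+t/m$ (the letters $m$, $n$ are interchanged there). The value of $q_0$ does not matter, as a shift of the argument changes a template by a bounded amount. Thus all the exponents may be computed from $P$ and $P^\ast$ by \eqref{eq:exponents}.

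Up to bounded factors, templates can be replaced with much simpler objects. For two nondecreasing $l$-tuples let us write $X\preceq Y$ if $X_l\leq Y_l$ and there is an index $i\in\{1,\ldots,l\}$ such that
\begin{equation} \label{eq:order}
  Y_j=X_j\ \ \text{ for }j<i,\qquad Y_j\geq X_{j+1}\ \ \text{ for }i\leq j<l.
\end{equation}
This relation is transitive: one takes the smaller of the two indices.

\begin{definition}
A \emph{scheme} is a pair of sequences $X^0\preceq X^1\preceq\ldots$ in $\R^m$ and $Y^0\preceq Y^1\preceq\ldots$ in $\R^n$ such that $t_k:=X_m^k=Y_n^k$ tends to $+\infty$. Its \emph{exponents} are
\[ a_p=\liminf_{k\to\infty}(t_k-X_p^k),\qquad b_p=\limsup_{k\to\infty}(t_{k+1}-X_p^k)\qquad(1\leq p\leq m), \]
and the numbers $a_p^\ast$, $b_p^\ast$ ($1\leq p\leq n$) defined likewise by $Y^k$.
\end{definition}

\begin{theorem} \label{t:schemes}
There is a constant $C=C(d)$ with the following property. For every matrix with finite exponents there is a scheme, and for every scheme with finite exponents there is a matrix, such that the numbers
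$\ln(1+\ga_p)$, $\ln(1+\gb_p)$, $\ln(1+\ga_p^\ast)$, $\ln(1+\gb_p^\ast)$
differ by at most $C$ from $a_p$, $b_p$, $a_p^\ast$, $b_p^\ast$, respectively, for all $p$.
\end{theorem}

We shall deduce Theorem \ref{t:general} from Theorem \ref{t:schemes}.

\section{Proof of Theorem \ref{t:2x2}} \label{sec:proof_1}

Let $m=n=2$. Set $h=P_1$, $h^\ast=P_1^\ast$, $A=q-P_1-P_2$, so that
\[ P=(h,\ q-A-h,\ A+h^\ast,\ q-h^\ast). \]
Transposition interchanges $h$, $h^\ast$ and preserves $A$. A piecewise linear triple $(A,h,h^\ast)$ comes from a template if and only if
\begin{itemize}
  \item[(T1)] $2h+A\leq q$, \ $2h^\ast+A\leq q$, \ $q\leq2A+h+h^\ast$;
  \item[(T2)] $h$, $h^\ast$, $A+h$, $A+h^\ast$ are nondecreasing and $1$-Lipschitz;
  \item[(T3)] on an interval where the first (second) inequality in (T1) is strict, $h$ (respectively, $h^\ast$) is convex with slopes in $\{0,1\}$; on an interval where the third one is strict, $A$ is concave with slopes in $\{1,0,-1\}$.
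\end{itemize}
We begin with some elementary relations.

\begin{lemma} \label{l:elementary}
Suppose that $\alpha,\alpha^\ast>1$, $\xi\leq\eta$, and that \eqref{eq:A}, \eqref{eq:D}, \eqref{eq:E} hold with their transposes. Then

\textup{(a)} $1/\alpha\leq\xi\leq\alpha^\ast=L(\xi)$;

\textup{(b)} for $x\geq\xi$ we have $\alpha L(x)\leq\beta x$, that is, $L(x)\leq M(x)$;

\textup{(c)} $0<u\leq v\leq\eta\leq H$;

\textup{(d)} $M$ is increasing, $R$ is increasing and concave on $(0,\infty)$, and $R(u)=\xi$.
\end{lemma}

\begin{proof}
Part (a) restates \eqref{eq:A} and its transpose. Part (b) at $x=\xi$ is \eqref{eq:D}, and $L(x)/x$ decreases. By \eqref{eq:E} we have $w:=1+\beta-\alpha\alpha^\ast\geq1/H_1$. So the function $(1+sH_1)/(w+s)$ of $s\geq0$ is nondecreasing and at most $H_1$. Its values at $0$, $\alpha\tau$, $\alpha\alpha^\ast$ are $u$, $v$, $\eta$. The inequality $\eta\leq H_2$ is equivalent to $\alpha L(\eta)\leq\beta\eta$, which follows from (b). Finally, $\beta>\sigma$ and $R(x)=(\beta-\sigma-1/x)/(\alpha\sigma)$, which gives (d).
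\end{proof}

\subsection{Necessity}

The inequalities \eqref{eq:A}--\eqref{eq:C} are known, and they settle the necessity in (ii). So let us take a template with finite exponents and $\alpha,\alpha^\ast>1$.

By a \emph{limit triple} we mean a locally uniform limit on $(0,\infty)$ of the triples $\lambda^{-1}(A,h,h^\ast)(\lambda q)$ along a sequence $\lambda\to\infty$. (For a related use of rescaling and compactness see \cite{roy_topology}.) A limit triple need not be piecewise linear, but it satisfies (T1)--(T3) and
\begin{equation} \label{eq:cone}
  (1+\alpha)h\leq q\leq(1+\beta)h,\qquad(1+\alpha^\ast)h^\ast\leq q\leq(1+\beta^\ast)h^\ast.
\end{equation}
By the Arzel\`a--Ascoli theorem, each of these four inequalities becomes an equality at $q=1$ for a suitable limit triple. In the rest of this subsection $(A,h,h^\ast)$ is a limit triple. The next two lemmas are also valid in the transposed form.

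Let $(q_1,q_2)$ be a component of the open set $\{2h+A<q\}$. Since $h/q$ stays in a compact subset of $(0,1)$, it follows from (T3) that $0<q_1<q_2<\infty$. There is a $t\in[q_1,q_2]$ such that $h$ is constant on $[q_1,t]$ and has slope $1$ on $[t,q_2]$. By (T2), $A$ is nondecreasing on $[q_1,t]$ and nonincreasing on $[t,q_2]$. The ratio $q/h$ strictly increases on $[q_1,t]$ and strictly decreases on $[t,q_2]$.

\begin{lemma} \label{l:pointwise}
For all $q$ we have $A\geq\sigma h$ and $P_2\leq\beta h/\alpha$. If $q=(1+\beta)h(q)$, then $A(q)\geq\sigma\beta h(q)/\alpha$.
\end{lemma}

\begin{proof}
If $2h+A=q$, then $P_2=h$, and everything follows from \eqref{eq:cone} and $\beta\geq\alpha$. Otherwise $q$ lies in a component $(q_1,q_2)$ as above. The minimum of $A/h$ over $[q_1,q_2]$ is attained at an endpoint, which gives the first claim. Next,
\[ \alpha P_2(q)\leq\alpha h(q_2)\leq q_2-h(q_2)=t-h(t)\leq\beta h(t)\leq\beta h(q). \]
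If $q=(1+\beta)h(q)$, then $q=t$, and
\[ A(t)\geq A(q_2)=q_2-2h(q_2)\geq(1-1/\alpha)(q_2-h(q_2))=\sigma\beta h(t)/\alpha. \qedhere \]
\end{proof}

Let us call $q$ a \emph{node} if $q=2A+h+h^\ast$ and $q$ does not lie in an open interval on which $h$ or $h^\ast$ has slope $1$. The nodes form a closed subset of $(0,\infty)$. At a node $P_2=A+h^\ast$, so Lemma \ref{l:pointwise} gives
\begin{equation} \label{eq:at_nodes}
  \alpha^\ast h^\ast\leq A+h^\ast\leq\beta h/\alpha,\qquad\alpha h\leq A+h\leq\beta^\ast h^\ast/\alpha^\ast.
\end{equation}
In particular, $h/h^\ast\leq H_1$ at every node.

\begin{lemma} \label{l:nodes}
\textup{(a)} On an open interval without nodes, $A$ has slope $1$ up to some point and is nonincreasing after it (either part may be empty). The nodes accumulate both at $0$ and at $\infty$.

\textup{(b)} If $c<c'$ are nodes, then $h(c')=h(c)$ or $h(c')\geq A(c)+h^\ast(c)$.

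\textup{(c)} Let $c$ be a node, let $q\geq c$, and let $h=h(c)$ at all the nodes in $[c,q)$. Then
$A(q)\leq\beta h(c)-A(c)-h^\ast(c)$.
\end{lemma}

\begin{proof}
(a) By (T2) and (T3), near a point which is not a node, $A$ is either nonincreasing or concave with integer slopes. If $A$ has slope $1$ immediately to the right of such a point, it therefore has slope $1$ on both sides. This proves the first claim. Where $A$ has slope $1$, both $h$ and $h^\ast$ are constant. Since $h/q$ and $A/q$ lie between positive constants, an interval without nodes can reach neither $0$ nor $\infty$.

(b) As $c'$ is a node, there is a $q_1\leq c'$ with $P_2(q_1)=h(q_1)=h(c')$: either $c'$ itself, or the left end of the component of $\{2h+A<q\}$ containing $c'$. If $h(c)<h(c')$, then $c<q_1$, and $P_2(c)\leq h(c')$.

(c) Let $c'$ be the supremum of the nodes in $[c,q)$, with $c'=c$ if $q=c$. By (a) there is a $q'\in[c',q]$ with $h(q')=h(c)$ and $A(q)\leq A(q')$. Then $q'\leq(1+\beta)h(c)$ and $A(q')\leq A(c)+q'-c$. It remains to substitute $c=2A(c)+h(c)+h^\ast(c)$.
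\end{proof}

\begin{lemma} \label{l:special}
Some limit triple has a node with $h/h^\ast\leq\xi$, and some limit triple has a node with $h/h^\ast\geq v$.
\end{lemma}

\begin{proof}
Take a limit triple and a point with $q=(1+\alpha^\ast)h^\ast(q)$. This is a minimum of $q/h^\ast$, so $2h^\ast+A=q$ there, and $A(q)=\tau h^\ast(q)$. As $A\geq\tau h^\ast$ everywhere, $A$ cannot have slope $1$ immediately to the left of $q$. By Lemma \ref{l:nodes}(a), at the first node $c\geq q$ we have
$\sigma h(c)\leq A(c)\leq A(q)\leq\tau h^\ast(c)$.

Now take a limit triple and a point with $q=(1+\beta^\ast)h^\ast(q)$, and let $c\leq q$ be the last node. Lemmas \ref{l:pointwise} and \ref{l:nodes}(c) give
\[ \tau\beta^\ast h^\ast(c)/\alpha^\ast\leq A(q)\leq(\beta-\sigma)h(c)-h^\ast(c). \qedhere \]
\end{proof}

Comparing Lemma \ref{l:special} with \eqref{eq:at_nodes}, we get $\alpha\alpha^\ast/\beta\leq\xi$ and $v\leq H_1$. These are \eqref{eq:D} and \eqref{eq:E}. The assumption $\xi\leq\eta$ has not been used so far, so their transposes hold as well.

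Suppose now that $\xi\leq\eta$ and that \eqref{eq:resonant} holds. The latter means that $\theta:=\sigma+1/H_1>1$. We have $L(x)\geq\theta x$ for $0<x\leq H_1$. So the sequence $L^k(\xi)$ increases, and there is a largest $K\geq0$ with $L^K(\xi)\leq H$. Let us prove \eqref{eq:resonance} for $k=K$.

\emph{Case $\beta\geq\alpha^2\alpha^\ast$.} Since $\sigma+1/\xi=\alpha^\ast/\xi\leq\alpha\alpha^\ast$, we have $R(\xi)\geq\alpha^\ast=L(\xi)\geq R(u)$. Hence $M^K(\xi)\geq\xi\geq u$. If $v\leq\xi$, then $M^K(R(v))\geq M^K(\xi)\geq v$. If $v>\xi$, then $M^K(R(v))\geq L^{K+1}(\xi)>H\geq v$.

\emph{Case $\beta<\alpha^2\alpha^\ast$.} Consider any limit triple. At its nodes $A+h^\ast\geq\theta h$. By Lemma \ref{l:nodes}(a),(b), the values of $h$ at the nodes form a sequence $(h_i)_{i\in\Z}$ with $h_{i+1}\geq\theta h_i$. Two nodes with the same $h$ have the same $h^\ast$. Indeed, otherwise the transposed Lemma \ref{l:nodes}(b) gives $h^\ast\geq\alpha h$ at the later one, and \eqref{eq:at_nodes} yields $\beta\geq\alpha^2\alpha^\ast$.

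Let $(A_i,h_i,h_i^\ast)$ be the value of the triple at the first node with $h=h_i$. Set $x_i=h_i/h_i^\ast$ and $y_i=\max(x_i,\xi)$. By Lemma \ref{l:pointwise} we have $A_i\geq\sigma y_ih_i^\ast$. Lemma \ref{l:nodes}(b),(c) and the transpose of (c) now give
\[ h_{i+1}\geq h_i^\ast L(y_i),\qquad
   A_{i+1}\leq\sigma h_i^\ast M(x_i),\qquad
   A_{i+1}\leq h_i^\ast(\beta^\ast-\alpha x_i). \]
The first and the third of these imply $\sigma L(x_i)\leq\beta^\ast-\alpha x_i$, that is, $x_i\leq H_2$. Thus $\xi\leq y_i\leq H$. Further, either $h_{i+1}^\ast=h_i^\ast$ or $h_{i+1}^\ast\geq\alpha h_i$. Accordingly,
\begin{equation} \label{eq:steps}
  \text{either}\quad L(y_i)\leq y_{i+1}\leq M(y_i),\qquad\text{or}\quad\xi\leq y_{i+1}\leq R(y_i).
\end{equation}
At most $K$ consecutive steps can be of the first kind. Note also that $M^k(y)$ increases with $k$ for $y\in[\xi,H]$.

For the first triple of Lemma \ref{l:special} we may suppose that $y_0=\xi$. After $k\leq K$ steps of the first kind there is a step of the second kind. Then $R(y_k)\geq\xi=R(u)$, and so $u\leq y_k\leq M^K(\xi)$.

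For the second triple we have $\bar y:=\sup y_i\geq v$. Going back from any $y_i$ to the latest step of the second kind, we get $y_i\leq M^K(R(\bar y))$. Hence the concave function $M^K(R(y))-y$ is nonnegative at $\bar y$. We have just seen that it is nonnegative at $u$. Therefore it is nonnegative at $v\in[u,\bar y]$, and \eqref{eq:resonance} is proved.

\subsection{Sufficiency}

A \emph{state} is a triple of positive numbers $(A,h,h^\ast)$ with $|h-h^\ast|\leq A$. Its \emph{time} is $2A+h+h^\ast$. Take two states $(A_0,h_0,h_0^\ast)$, $(A_1,h_1,h_1^\ast)$ with $A_1\geq A_0$ and with times $q_0$, $q_1$. Set $T=A_0+A_1+h_0+h_0^\ast$. We call $t\geq T$ a \emph{starting time for $h$} if
\begin{equation} \label{eq:starting}
  t\leq h_0+A_1+h_1,\qquad t\leq2h_0+3A_1.
\end{equation}
For $t=T$ the second inequality is automatic, and the first one says that $h_1\geq A_0+h_0^\ast$. Starting times $t^\ast$ for $h^\ast$ are defined by transposition. On $[q_0,q_1]$ set $A(q)=\min(A_0+q-q_0,A_1)$ and
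\begin{equation} \label{eq:cell}
  h(q)=
  \begin{cases}
    h_0, & q\leq T, \\
    \min\big(h_0+(q-t)_+,\ \tfrac12(q-A_1),\ h_1\big), & q\geq T,
  \end{cases}
\end{equation}
where $z_+=\max(z,0)$. We call the resulting triple a \emph{cell} in either of two situations:

-- $t=T$, $h_1^\ast=h_0^\ast$, and $h^\ast(q)$ is constant;

-- $\min(t,t^\ast)=T$, and $h^\ast(q)$ is given by the transpose of \eqref{eq:cell}.

\begin{lemma} \label{l:cell}
A cell joins the two given states, and any chain of consecutive cells satisfies \textup{(T1)--(T3)}.
\end{lemma}

\begin{proof}
We have $2h_0+A_1\leq T$. So $h$ is constant up to $t$, and then has slope $1$ until it meets the line $2h+A_1=q$ at the height $t-h_0-A_1\leq h_1$. It follows this line up to the time $A_1+2h_1\leq q_1$, and is constant afterwards. The same applies to $h^\ast$, unless it is constant. This gives (T2), (T3) and the first two inequalities in (T1). At a junction of two cells $q=2A+h+h^\ast$, so (T3) asks nothing of $A$ there. If $2h+A<q$ at a junction, then the left slope of $h$ is $0$, and likewise for $h^\ast$. So (T3) holds across junctions too.

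The third inequality in (T1) is clear on $[q_0,T]$. On $[T,q_1]$ we need $h+h^\ast\geq q-2A_1$. Number the terms of the minimum in \eqref{eq:cell} by $1,2,3$; a constant $h^\ast$ counts as term $3$. By symmetry there are six pairs to check. For $(1,1)$ the sum is at least $h_0+h_0^\ast+q-T\geq q-2A_1$. For $(1,2)$ the worst case is $q=t$, which is the second inequality in \eqref{eq:starting}. For $(1,3)$ use the first inequality in \eqref{eq:starting} and $h_1-h_1^\ast\leq A_1$. The pair $(2,2)$ is trivial. The pairs $(2,3)$ and $(3,3)$ follow from $q\leq q_1\leq3A_1+2h_1^\ast$.
\end{proof}

Consider an infinite chain of cells along which $h,h^\ast\to\infty$. The ratio $q/h$ increases where $h$ is constant and decreases elsewhere. Hence
\begin{equation} \label{eq:limsup}
  \limsup q/h=\limsup t/h_0,\qquad\limsup q/h^\ast=\limsup t^\ast/h_0^\ast,
\end{equation}
where the limits on the right are taken over the cells in which the starting times are defined. If all the states satisfy $A\geq\max(\sigma h,\tau h^\ast)$, then so does the whole chain, and by (T1)
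\begin{equation} \label{eq:liminf}
  q\geq(1+\alpha)h,\qquad q\geq(1+\alpha^\ast)h^\ast.
\end{equation}
Each of the bounds \eqref{eq:liminf} is attained in any cell which has two starting times and satisfies $A_1=\sigma h_1=\tau h_1^\ast$.

Now let the conditions of Theorem \ref{t:2x2}(i) hold. For $x\geq\xi$ set
\[ N(x)=\max(\sigma x,x-1),\qquad S(x)=(N(x),x,1). \]
By Lemma \ref{l:elementary}(a), $S(x)$ is a state with $A\geq\max(\sigma h,\tau h^\ast)$. Put $x_\infty=1/(1-\sigma)$ if $\sigma<1$, and $x_\infty=\infty$ otherwise. The conditions $x\leq x_\infty$, $L(x)\geq x$, $N(x)=\sigma x$ are equivalent. In particular, $\xi\leq x_\infty$ and $S(\xi)=(\tau,\xi,1)$. The inequality \eqref{eq:resonant} says that $H_1<x_\infty$.

Fix $\e>0$, and define $M_\e$, $R_\e$ like $M$, $R$ with $\beta+\e$ in place of $\beta$. We use two kinds of cells leading from $S(x)$ to a multiple of $S(x')$. All cells may be rescaled.

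\emph{Move I.} Suppose that $x'\geq N(x)+1$ and $N(x')\leq(\beta+\e)x-N(x)-1$. Take the cell from $S(x)$ to $S(x')$ with constant $h^\ast$. For $x,x'\leq x_\infty$ the conditions read $L(x)\leq x'\leq M_\e(x)$.

\emph{Move II.} Suppose that $x\leq\min(\eta,x_\infty)$ and $\xi\leq x'\leq\min(R_\e(x),x_\infty)$. Take $(M_\e(x)/x')S(x')$ as the final state, and $t=t^\ast=T=(1+\beta+\e)x$. This is a cell, since $h_1=M_\e(x)\geq L(x)\geq x$ and $h_1^\ast\geq\alpha x$.

In both moves the starting times satisfy
\begin{equation} \label{eq:eps}
  t/h_0\leq(1+\e)(1+\beta),\qquad t^\ast/h_0^\ast\leq(1+\e)(1+\beta^\ast).
\end{equation}

\begin{lemma} \label{l:reach}
Finitely many moves lead from $\xi$ to a point $x$ such that either $v\leq x\leq\min(H,x_\infty)$ or $x=\eta>x_\infty$. If \eqref{eq:resonant} fails, we can also ensure that $x\geq\eta$.
\end{lemma}

\begin{proof}
Suppose that \eqref{eq:resonant} holds, and take $k$ from \eqref{eq:resonance}. By Lemma \ref{l:elementary}(b) and continuity, $k$ moves I lead from $y\geq\xi$ to any point of $[L^k(y),M^k(y)]$ not exceeding $H$. The intermediate points do not exceed $H<x_\infty$ either, because $L(H)>H$.

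Assume that no point of $[v,H]$ can be reached. The point $\min(M^k(\xi),H)$ can be reached, so it lies in $[u,v)$. From a reachable $y\in[u,v)$, one move II and $k$ moves I lead to $\min(M^k(R_\e(y)),H)$. By \eqref{eq:resonance} and concavity, $M^k(R(y))\geq y$ on $[u,v]$. As $R_\e=R+\e/(\alpha\sigma)$, we get $M^k(R_\e(y))\geq y+\delta$ with $\delta>0$ independent of $y$. So $[u,v)$ contains a reachable point which is at least $y+\delta$. Iterating, we obtain a contradiction.

Suppose that \eqref{eq:resonant} fails. Then $\sigma<1$, $H_1\geq x_\infty$, and by \eqref{eq:A}
\[ \beta^\ast\geq\alpha\alpha^\ast x_\infty\geq(2\alpha-1)x_\infty=\sigma+(1+\alpha\sigma)x_\infty. \]
Thus $H\geq x_\infty$. Move I leads from $x\in[\xi,x_\infty]$ to $\min(M_\e(x),x_\infty)$, and $M_\e(x)\geq(1+\e/\sigma)x$. So we reach $x_\infty$, which is enough if $\eta\leq x_\infty$. Let $\eta>x_\infty$. The inequality \eqref{eq:B} is equivalent to $(\beta-1)\eta\geq\eta-1$, so $(\beta-1)x\geq x-1$ on $[0,\eta]$. Hence move I leads from $x\in[x_\infty,\eta]$ to $\min((1+\e)x,\eta)$, and we reach $\eta$.
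\end{proof}

We close the chain of Lemma \ref{l:reach} by a cell from $S(x)$ to $(A_1,A_1/\sigma,A_1/\tau)$, which is a multiple of $S(\xi)$. We choose
\[ T=\min\big((1+\beta)x,\ 1+\beta^\ast\big),\qquad A_1=T-N(x)-x-1,\qquad t^\ast=1+\beta^\ast. \]
There are three cases to check.

(a) \emph{$x=\eta>x_\infty$.} Take $t=t^\ast=T$. Here $A_1=(\beta-1)x$. We need $A_1\geq x-1$, $A_1\geq\sigma x$ and $A_1\geq\tau(2x-1)$. These are \eqref{eq:B}, $\beta\geq\alpha$ and \eqref{eq:C}, respectively.

(b) \emph{$v\leq x\leq\min(\eta,x_\infty)$.} Take $t=T=(1+\beta)x$. Here $A_1=\sigma M(x)\geq\sigma L(x)\geq N(x)$, so $t$ is a starting time. The inequality $x\geq v$ says that $A_1\geq\tau\beta^\ast/\alpha^\ast$, which is the first condition \eqref{eq:starting} for $t^\ast$. The second one is automatic if $x=\eta$. If $x<\eta$, then \eqref{eq:resonant} holds, and by \eqref{eq:A}
\[ (1-2\tau)\beta^\ast\leq(2-\alpha)\beta^\ast/\alpha<\alpha^\ast. \]
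Hence $\beta^\ast-1<3\tau\beta^\ast/\alpha^\ast\leq3A_1$, as required.

(c) \emph{$\eta<x\leq\min(H,x_\infty)$.} Here $t^\ast=T$ and $A_1=\beta^\ast-\alpha x$. The inequality $x\leq H$ says that $A_1\geq\tau\alpha x$ and $A_1\geq\sigma L(x)$. So $A_1\geq N(x)$, and $T$ is a starting time for both $h$ and $h^\ast$.

If $u\leq\xi$, we take $t=T$. Then move II from $\xi$ to $\xi$ is available, and we put it at the beginning of the chain. It has $t/h_0=1+\beta+\e$.

If $u>\xi$, we take $t=(1+\beta)x$. To justify this, note that \eqref{eq:D} gives $\alpha\alpha^\ast/\xi\leq\beta<\alpha\alpha^\ast-1+1/\xi$. Hence $\xi>1$ and $\beta<\alpha\alpha^\ast$. It follows that $\sigma\beta/\alpha<\sigma\alpha^\ast<\tau\alpha$ and $\beta-1<2\tau\alpha$. Together with $A_1\geq\tau\alpha x$, these give \eqref{eq:starting}.

Thus for each $\e>0$ we have a chain from $S(\xi)$ to some $\lambda S(\xi)$. It satisfies \eqref{eq:eps}, and it has a cell with $t/h_0\geq1+\beta$ and a cell with $t^\ast/h_0^\ast=1+\beta^\ast$. The bounds \eqref{eq:liminf} hold along it and are attained in the closing cell. That cell also shows that $\lambda\geq\max(\alpha^\ast/\xi,\alpha\xi)\geq\sqrt{\alpha\alpha^\ast}>1$. Let us join rescaled copies of these chains with $\e\to0$. By Lemma \ref{l:cell}, \eqref{eq:limsup} and \eqref{eq:liminf} we get a template with the exponents $\alpha,\beta,\alpha^\ast,\beta^\ast$. Proposition \ref{prop:dfsu} completes the proof of (i).

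It remains to prove the sufficiency in (ii). If one of $\beta$, $\beta^\ast$ equals $1$, then so does the other, and the template $P_j=q/2$ will do. Otherwise we may assume that $1<\beta\leq\beta^\ast$. For small $\e>0$ the quadruple $(1+\e,\beta,1+\e,\beta^\ast)$ satisfies the conditions of (i), with \eqref{eq:resonant} false. So we have a chain as above from $(\e,1,1)$ to a multiple of this state. The conditions \eqref{eq:starting} persist if $h_1=h_1^\ast$ is doubled, so we can end the chain at a multiple of $(\e/2,1,1)$. Join such chains for $\e,\e/2,\e/4,\ldots$ The resulting template has regular exponents $\beta$, $\beta^\ast$, and $\liminf q/h=\liminf q/h^\ast=2$. \qed

\section{Proof of Theorems \ref{t:general}, \ref{t:schemes}} \label{sec:proof_2}

We use two operations on schemes. First, a nondecreasing function tending to $+\infty$ may be applied to all the coordinates, and the result is a scheme. Second, of several terms with the same $t_k$ we may keep only the last one. By transitivity of $\preceq$ the result is a scheme, and its exponents are the same.

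\subsection{From templates to schemes}

In this subsection and the next one the implied constants depend only on $d$. Let $P$ be a template with finite exponents. Increasing $q_0$, we may assume that $0<P_j<q$ for all $j$. Recall that $F_m=F_n^\ast$.

\begin{lemma} \label{l:chain}
If $P_i$ is not constant on $[q,2q]$ for some $i\leq m$, then $P_j(4q)\geq P_{j+1}(q)/d$ for $i\leq j<m$, and $F_m(4q)\geq q/2$.
\end{lemma}

\begin{proof}
Let $P_i$ have positive slope near $s\in(q,2q)$, and let $i\leq j\leq m$. If $P_j<P_{j+1}$ on $[s,4q]$, then $F_j$ has slope at least $1$ there. So $jP_j(4q)\geq F_j(4q)\geq2q$, which suffices. Otherwise $P_j(s')=P_{j+1}(s')$ for some $s'\in[s,4q]$, whence $P_j(4q)\geq P_{j+1}(q)$. For $j=m$ we then have $2F_m(s')\geq P_m(s')+P_n^\ast(s')=s'\geq q$.
\end{proof}

Consider the $d$ functions $P_1,\ldots,P_m,P_1^\ast,\ldots,P_n^\ast$. We cut $[q_0,\infty)$ into consecutive intervals $[w,2^rw]$. Here $r\geq1$ is the least integer such that each of these functions which is nonconstant on $[w,2^rw]$ is already nonconstant on $[w,2^{r-1}w]$. Clearly, $r\leq d+1$. Let $[V_k,W_k]$, $k\geq0$, be those intervals on which at least one of the functions is nonconstant. Then $V_k\asymp W_k$, and all $d$ functions are constant on $[W_k,V_{k+1}]$. By monotonicity, for $p\leq m$,
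\begin{equation} \label{eq:sampling}
  \liminf_{q\to\infty}\frac q{P_p(q)}\asymp\liminf_{k\to\infty}\frac{W_k}{P_p(W_k)}\,,\qquad
  \limsup_{q\to\infty}\frac q{P_p(q)}\asymp\limsup_{k\to\infty}\frac{W_{k+1}}{P_p(W_k)}\,.
\end{equation}
Since $F_p\asymp P_p$, the left-hand sides are comparable to $1+\ga_p$ and $1+\gb_p$.

By Lemma \ref{l:chain}, its transpose, and the choice of $r$, we have $P_m(W_k)\asymp P_n^\ast(W_k)\asymp W_k$. Let $i=i(k)$ be the least index below $m$ with $P_i(W_{k+1})>P_i(W_k)$, and let $i=m$ if there is none. For the same reason, $P_j(W_{k+1})\geq P_{j+1}(W_k)/d$ for $i\leq j<m$. Set $X_m^k=W_k$, and for $j<m$ set $X_j^0=P_j(W_0)$,
\[ X_j^{k+1}=
   \begin{cases}
     X_j^k, & j<i, \\
     \max\big(X_{j+1}^k,\ P_j(W_{k+1})\big), & i\leq j<m.
   \end{cases} \]
These tuples are nondecreasing and $X^k\preceq X^{k+1}$. Descending induction on $j$ shows that $P_j(W_k)\leq X_j^k\leq C_jP_j(W_k)$ for all $k$, where $C_m\ll1$ and $C_j=dC_{j+1}$. Define $Y^k$ by $P^\ast$ in the same way. By \eqref{eq:sampling} and its transpose, the logarithms of $X^k$, $Y^k$ form the scheme required in Theorem \ref{t:schemes}.

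\subsection{From schemes to templates}

Given a scheme, let us exponentiate its coordinates, round them up to integer powers of $d$, and remove the repetitions of the last coordinate. We get a scheme $(X^k,Y^k)$ with positive coordinates in which $Q_k=X_m^k=Y_n^k$ satisfies $Q_{k+1}\geq dQ_k$. For the exponents of the original scheme we have $e^{a_p}\asymp\liminf Q_k/X_p^k$ and $e^{b_p}\asymp\limsup Q_{k+1}/X_p^k$, and likewise for $Y^k$.

We next equalize the sums of the coordinates. Let $i=i(k)$ be an index as in \eqref{eq:order} for $X^k\preceq X^{k+1}$. For $j<m$ set $x_j^0=X_j^0$,
\[ x_j^{k+1}=
   \begin{cases}
     x_j^k, & j<i, \\
     \max\big(x_{j+1}^k,\ X_j^{k+1}\big), & i\leq j<m,
   \end{cases} \]
and define $x_m^k$ by $x_1^k+\ldots+x_m^k=dQ_k$. Induction on $k$ gives
\[ x_1^k\leq\ldots\leq x_{m-1}^k\leq Q_k\leq x_m^k\leq dQ_k,\qquad X_j^k\leq x_j^k\leq dX_j^k,\qquad x^k\preceq x^{k+1}. \]
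Define $y^k$ by $Y^k$ in the same way, and put
\[ W_k=x_m^k+y_n^k,\qquad V_{k+1}=W_{k+1}-d(Q_{k+1}-Q_k). \]
Then $(d+2)Q_k\leq W_k\leq2dQ_k$, and $W_k\leq2Q_{k+1}\leq V_{k+1}<W_{k+1}$.

On $[W_k,V_{k+1}]$ set $P_j=x_j^k$ for $j\leq m$. On $[V_{k+1},W_{k+1}]$ set
\[ P_j=\min\big(\max(z,x_j^k),\ x_j^{k+1}\big), \]
where $z=z(q)$ increases from $x_i^k$ to $x_m^{k+1}$ in such a way that $F_m$ has slope $1$. Define $P_1^\ast,\ldots,P_n^\ast$ by $y^k$ in the same way, and put $P_{d+1-j}=q-P_j^\ast$. Let us check that $P$ is a template.

The slopes lie in $[0,1]$, and the sum of the coordinates is $nq$, as $F_m=F_n^\ast$. The only order relation in doubt is $P_m+P_n^\ast\leq q$. It is clear on $[W_k,V_{k+1}]$. On $[V_{k+1},W_{k+1}]$, once $P_m$ exceeds $Q_{k+1}$, it has slope $1$. Therefore
\[ P_m\leq\max\big(Q_{k+1},\ x_m^{k+1}-W_{k+1}+q\big)=\max\big(Q_{k+1},\ q-y_n^{k+1}\big), \]
and similarly $P_n^\ast\leq\max(Q_{k+1},q-x_m^{k+1})$. Each of the four possible sums is at most $q$.

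The slope of $F_m$ is $0$ or $1$, and it drops only at the points $W_k$, where $P_m=P_{m+1}$. Let $j<m$. Then $F_j$ is constant on $[W_k,V_{k+1}]$, and also on $[V_{k+1},W_{k+1}]$ if $j<i$. If $j\geq i$, then on the latter interval $F_j$ has slope $1$ while $z<x_{j+1}^k$ and slope $0$ while $z>x_j^{k+1}$. On the nonempty closed range of $z$ in between we have $P_j=P_{j+1}$. So the convexity condition holds for $j\leq m$, and by transposition for $j>m$.

Thus $P$ is a template. The relations \eqref{eq:sampling} hold for it, with $W_k\asymp Q_k$ and $P_p(W_k)\asymp X_p^k$, and so do their transposes. Proposition \ref{prop:dfsu} completes the proof of Theorem \ref{t:schemes}. \qed

\subsection{The logarithmic limit set}

The finite quadruples $(a_1,b_1,a_1^\ast,b_1^\ast)$ of schemes form a cone. By Theorem \ref{t:schemes}, its closure is $\gL_{m,n}$.

Take a scheme with finite exponents and with $t_k$ strictly increasing. Let $r_0<r_1<\ldots$ be those $t_k$ for which $X_1^k>X_1^{k-1}$. For $r_i=t_k$ put $r_i^-=t_{k-1}$ and $s_i=X_1^k$. Then
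\[ a_1=\liminf(r_i-s_i),\qquad b_1=\limsup(r_{i+1}-s_i), \]
and consequently
\begin{equation} \label{eq:gaps}
  \limsup(r_{i+1}-r_i)\leq b_1-a_1.
\end{equation}
At each $r_i$ the relation \eqref{eq:order} holds with the index $1$. So at $r_i$ the $(m-1)$-th coordinate becomes at least $r_i^-$, and each subsequent $r_{i'}$ passes this bound to the preceding coordinate. Hence $s_{i+m-2}\geq r_i^-$, and
\begin{equation} \label{eq:spans}
  a_1\leq\liminf(r_{i+m-2}-r_i^-),\qquad b_1\leq\limsup(r_{i+m-1}-r_i^-).
\end{equation}
The transposed relations hold for the numbers $r_i^\ast$ defined by $Y^k$. Both $(r_i)$ and $(r_i^\ast)$ are subsequences of $(t_k)$, so
\begin{equation} \label{eq:all_gaps}
  \limsup(t_{k+1}-t_k)\leq\min(b_1-a_1,\ b_1^\ast-a_1^\ast).
\end{equation}
Part (i) of Theorem \ref{t:general} follows from \eqref{eq:gaps}--\eqref{eq:all_gaps} by passing to the closure.

To prove (ii), let $\gamma^\ast=\rho\gamma$ with a positive integer $\rho$. Set $t_k=k\gamma$, $Y_n^k=t_k$, and
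\begin{align*}
  X_j^k&=t_k-\min\big(a,\ (m-j)\gamma\big) && (j\leq m), \\
  Y_j^k&=\lfloor k/\rho\rfloor\gamma^\ast-\min\big(a^\ast,\ (n-1-j)\gamma^\ast+\gamma\big) && (j<n).
\end{align*}
Then $X^k\preceq X^{k+1}$ with the index $1$. Also $Y^k\preceq Y^{k+1}$, with the index $1$ if $\rho$ divides $k+1$ and the index $n$ otherwise. By \eqref{eq:log}, for $j=1$ the two minima equal $a$ and $a^\ast$. So the quadruple of this scheme is $\vec w$.

To prove (iii), we may assume that $\gamma=1\leq\gamma^\ast$. Then
\[ \vec w=\big(m-1,\ m,\ (n-2)\gamma^\ast+1,\ (n-1)\gamma^\ast+1\big). \]
Take a scheme whose quadruple is within a small $\e$ of $\vec w$. Below, the indices are large and the implied constants depend on $d$ and $\gamma^\ast$. By \eqref{eq:gaps} we have $r_i-r_{i-1}\leq1+O(\e)$. The first inequality in \eqref{eq:spans} then forces $r_i-r_i^-\geq1-O(\e)$. Since $r_{i-1}\leq r_i^-$, we conclude that $r_i-r_{i-1}=1+O(\e)$, and that every $t_k\in[r_{i-1},r_i)$ equals $r_{i-1}+O(\e)$.

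The differences $r_{i+1}^\ast-r_i^\ast$ are at most $\gamma^\ast+O(\e)$. By what we have just shown, each of them is within $O(\e)$ of an integer. So they are at most $\lfloor\gamma^\ast\rfloor+O(\e)$. The transpose of the second inequality in \eqref{eq:spans}, together with \eqref{eq:all_gaps}, gives
\[ (n-1)\gamma^\ast+1\leq(n-1)\lfloor\gamma^\ast\rfloor+1+O(\e). \]
As $n\geq2$ and $\e$ is arbitrarily small, $\gamma^\ast$ is an integer. Theorem \ref{t:general} is proved. \qed

\end{document}
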